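# The unitary representations of the unitary group of a C\*-algebra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the Kirillov–Olshanski theorem from the compact operators to all C\*-algebras. Up to a central twist, every strongly continuous unitary representation of the connected unitary group U₀(A) is a direct sum of mixed tensor representations. In particular, every irreducible representation is norm continuous. For von Neumann algebras no twist is needed. When A has no finite-dimensional representations, we parametrize the unitary dual and determine the indecomposable characters. This proves a conjecture of Enomoto and Izumi for the connected unitary group, including their test case, the Jiang–Su algebra.

## 1. Introduction

Landsman [La] tried to rebuild, by Rieffel induction, the representations of the group of unitaries in 1 + K(ℓ²). He chose this group because it is one of the few infinite-dimensional Lie groups whose irreducible representations are known. We determine the representations when K(ℓ²) is replaced by an arbitrary C\*-algebra. The problem goes back to Paterson [Pa]; see [BN1, BN2].

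### Previous results

- Kirillov [Ki] and Olshanski [Ol] solved the case A = K(ℓ²). Pickrell [Pi] treated the separable representations for A = B(ℓ²). See [Ne] for an account and extensions.
- Solecki [So] treated the commutative groups L⁰(μ,𝕋) and C(Ω,𝕋), with Ω compact, metrizable and zero-dimensional.
- Neeb–Seppänen [NS] and Janssens–Neeb [JN] classified the irreducible representations for A = Mₙ(C(Ω)), assuming norm continuity.
- Beltiţă and Neeb [BN1, BN2] constructed Schur–Weyl and polynomial representations for general A. They showed that the Schur–Weyl representations do not exhaust the dual in general. Nessonov [Nes] studied spatial tensor representations for II₁ factors.
- Enomoto and Izumi [EI] found the characters for II₁ factors, unital simple AF algebras and certain algebras of tracial rank zero. They proposed a formula for all simple unital C\*-algebras, and left the Jiang–Su algebra as the first open case.

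To my knowledge, no classification of all representations was known for any factor of type II or III, or for any infinite-dimensional simple unital C\*-algebra.

### New results

Let U₀(A) be the identity component of the unitary group of A in the norm topology. If A is nonunital, use the unitaries in 1 + A. Let G(A) be the universal covering group. A *representation* of a group is unitary and strongly continuous. No separability is assumed.

A *tensor representation of type (p,q)* is a subrepresentation of

u ↦ σ₁(u)⋯σ_p(u) σ′₁(u\*)⋯σ′_q(u\*),  (1)

where the σᵢ and σ′ⱼ are mutually commuting unital \*-representations of A and A^op respectively, unitized if necessary. The Hilbert space need not split as a tensor product. For example, any Hilbert bimodule gives a representation of type (1,1). Tensor representations are norm continuous.

A bounded hermitian trace τ on A defines a character χ_τ(exp ia) = e^{iτ(a)} of G(A).

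**Theorem A.** *Let A be any C\*-algebra and ρ a representation of G(A). Then ρ = χλ, where χ is a representation with values in the centre of ρ(G(A))″ and λ is a direct sum of tensor representations. Consequently:*

1. *Every factor representation is the product of some χ_τ and a tensor representation, and so is norm continuous.*
2. *If A has no tracial state, every representation is a direct sum of tensor representations.*
3. *All factor representations of U₀(A) are of type I if and only if A is of type I.*

The factor χ cannot be omitted. For A = C[0,1] the group is abelian and has Gaussian representations.

**Theorem B.** *Let N be a von Neumann algebra. Every representation of U(N), with its norm topology, is a direct sum of tensor representations. It is continuous for the σ-strong topology if and only if all the σᵢ and σ′ⱼ can be chosen normal.*

Let T_{p,q}(A) = A^{⊗p} ⊗ (A^op)^{⊗q}, with the maximal C\*-norm. Let S_{p,q}(A) be its fixed algebra under the permutation group Σ = 𝔖_p × 𝔖_q. Put Γ(x) = x^{⊗p} ⊗ (x\*)^{⊗q}.

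A nondegenerate representation θ of S_{p,q}(A) extends canonically to S_{p,q}(A\*\*); see §7. Let θ° be the restriction of u ↦ θ(Γ(u)) to the closed span of the ranges of the projections

P_{e,f} = θ(e^{⊗p} ⊗ f^{⊗q}),

where e, f run over pairs of orthogonal projections in A\*\*. This is the analogue of passing to traceless tensors.

**Theorem C.** *Suppose A has no nonzero finite-dimensional representation. Then (τ,p,q,θ) ↦ χ_τ θ° is a bijection onto the unitary dual of G(A). Here τ runs over the bounded hermitian traces, p,q ≥ 0, and θ runs over the classes of irreducible representations of S_{p,q}(A). The representation descends to U₀(A) exactly when χ_τ does.*

For A = K(ℓ²) we have τ = 0, and the θ correspond to pairs of Young diagrams. This is the Kirillov–Olshanski list.

**Theorem D.** *Let A be unital, with no nonzero finite-dimensional representation. The continuous indecomposable characters of U₀(A) are exactly the functions*

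u ↦ ψ(u) τ₁(u)⋯τ_p(u) τ′₁(u\*)⋯τ′_q(u\*),

*where ψ: U₀(A) → 𝕋 is a continuous homomorphism and the τᵢ, τ′ⱼ are extremal tracial states.*

This is the formula proposed in [EI], for the identity component. The unitary group of the Jiang–Su algebra is connected, so that case is settled. We do not treat the other components of U(A).

### Method and background

In §3 we extend ρ to an AW\*-algebra. In §4 we find norm-continuous subrepresentations after twisting. In §5 we identify them by Rieffel induction [Ri1] from a highest weight space. The use of vectors fixed by the unitary group of a corner is due to Olshanski [Ol].

We use the standard theory of AW\*-algebras [Be]: type decomposition, comparison and halving of projections, and polar decomposition. In an AW\*-algebra, self-adjoint elements of finite spectrum are dense in the self-adjoint part, and every unitary is e^{ia} with ‖a‖ ≤ π. In a finite AW\*-algebra, partial isometries extend to unitaries. Other cited results are stated where they are used.

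## 2. Null nets

In §§2–5 all algebras called A or M are unital. Let ρ be a representation of G(A) on H. For a ∈ A_sa put

W(a) = ρ(exp ia),  W(ta) = e^{itX(a)},  m_ξ(r) = sup{‖W(a)ξ − ξ‖ : ‖a‖ ≤ r}.

Then m_ξ(r) → 0 as r → 0. We use four elementary facts.

**(P1)** If ‖a − b‖ ≤ 1, then ‖W(a)ξ − W(b)ξ‖ ≤ m_ξ(2‖a − b‖). To see this, take the principal logarithm of e^{−ia}e^{ib} and lift along the segment from a to b.

**(P2)** A map W: A_sa → U(H) comes from a representation exactly when the following hold: it is strongly continuous at 0; each t ↦ W(ta) is a homomorphism; and W(a)W(b) = W(−i log(e^{ia}e^{ib})) for ‖a‖, ‖b‖ ≤ 1/4. This is because G(A) is simply connected.

**(P3)** By the Trotter product and commutator formulas, the Lie algebra of a closed subgroup is a closed Lie subalgebra. If I is a closed ideal and x ∈ I_sa, then exp(−ia)exp(i(a+x)) lies in the closed subgroup generated by exp(iI_sa).

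**(P4)** Representations with commutative image correspond to continuous homomorphisms W of the additive group A_sa that are trivial on all i[a,b].

A bounded net (a_α) in A_sa is *null* if W(ta_α) → 1 strongly for every t. A net (D_α) of hereditary C\*-subalgebras is *small* if every bounded self-adjoint net with a_α ∈ D_α is null. Equivalently, for each ξ, the supremum of ‖W(a)ξ − ξ‖ over self-adjoint contractions a ∈ D_α tends to 0.

**Lemma 2.1.** *A sequence (aₙ) of pairwise orthogonal self-adjoint contractions is null.*

*Proof.* Let ‖ξ‖ = 1. The operators X(aₙ) commute strongly. Averaging W(∑ tₙaₙ) over |tₙ| ≤ δ gives, with sinc x = (sin x)/x,

⟨∏_{n≤k} sinc(δX(aₙ)) ξ, ξ⟩ ≥ 1 − m_ξ(δ).  (2)

The product tends to zero wherever X(aₙ) does not tend to zero. That set therefore has joint spectral measure at most m_ξ(δ) for every δ, and hence measure zero. ∎

**Lemma 2.2.** *Let Λ be a directed set.*

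(a) *For ξ ∈ H, the bounded self-adjoint nets with W(ta_α)ξ → ξ for all t form a norm-closed real subspace of ℓ^∞(Λ,A). It is closed under i[·,·].*

(b) *Let (D_α) be small and let D = ∏D_α ⊂ ℓ^∞(Λ,A). Let 𝒮 be a set of bounded self-adjoint nets s such that W(ts_α) converges strongly for every t. Put C = C\*(1,𝒮), and let I be the closed span of CDC. If x, y ∈ C + I are self-adjoint and x − y ∈ I, then W(x_α) − W(y_α) → 0 strongly.*

*Proof.* (a) The elements k ∈ G(ℓ^∞(Λ,A)) with ρ(k_α)ξ → ξ form a closed subgroup. Apply (P3).

(b) Let L be the complex span of the null nets. By (a), it is a closed \*-invariant Lie algebra, and it contains D. Conjugation by e^{its}, for s ∈ 𝒮, preserves null nets. Differentiating gives [s,L] ⊂ L.

Let d ∈ D be positive. Then L contains [s,d²], the element dsd ∈ D, and

[[s,d],d] = sd² − 2dsd + d²s.

Hence sd² ∈ L, and so sD ⊂ L.

Suppose wD ⊂ L and w′D ⊂ L. For d, d′ ∈ D we have

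wdd′w′\* = [wd, d′w′\*] + d′w′\*wd ∈ L.

Thus wDw′\* ⊂ L. In particular swd = [s,wd] + wds ∈ L. By induction, wD ⊂ L for every word w in 𝒮, and therefore I ⊂ L.

Since D is hereditary, I is an ideal of C + I. The conclusion follows from (P3). ∎

## 3. Extension to an AW\*-algebra

A representation of G(M), with M an AW\*-algebra, is *order continuous* if (gₙMgₙ) is small for every decreasing sequence of projections gₙ with infimum 0.

**Proposition 3.1.** *Let ρ be a representation of G(A) on H. There are an AW\*-algebra M, a unital \*-homomorphism A → M, and an order-continuous representation of G(M) on H which pulls back to ρ and generates the same von Neumann algebra.*

*Proof.* We consider pairs (A,W) on the fixed space H.

**Step 1: tight morphisms.** A *tight morphism* (A,W) → (A′,W′) is a unital \*-homomorphism j with W′∘j = W and the following property. For every x ∈ A and every self-adjoint contraction a′ ∈ A′, the operator W′(j(x)\*a′j(x)) lies in the strong closure of

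{W(x\*ax) : a ∈ A_sa, ‖a‖ ≤ 1}.

Tight morphisms compose. Taking x scalar shows that they preserve the functions m_ξ and the generated von Neumann algebra.

Call a pair *faithful* if no nonzero closed ideal acts trivially. Apply Lemma 2.2 with Λ a point. It shows that there is a largest ideal acting trivially, and that W descends to the quotient. The quotient is faithful and the quotient map is tight. The lemma also shows that, in a faithful pair, no nonzero hereditary subalgebra acts trivially.

A morphism out of a faithful pair is injective. Given a chain of faithful pairs and tight inclusions, (P1) and (P2) extend W to the C\*-inductive limit. The inclusions into the limit are tight. The limit is faithful, because a nonzero closed ideal meets some member of the chain nontrivially.

**Step 2: adjoining a support.** Let C₀(Ω) ⊂ A be a commutative C\*-subalgebra. For each compact K ⊂ Ω choose e_K ∈ C_c(Ω) with 0 ≤ e_K ≤ 1 and e_K = 1 on K. Take e_K = 1_K if K is open.

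A *support* of C₀(Ω) is a projection e such that eh = h for all h ∈ C₀(Ω), and such that for every ξ

sup{‖W((e − e_K)a(e − e_K))ξ − ξ‖ : a = a\*, ‖a‖ ≤ 1} → 0  (3)

as K increases. Supports persist under tight morphisms. We construct a support in a tight extension.

Let D_K be the hereditary subalgebra generated by C₀(Ω∖K). The net (D_K) is small. Otherwise there are ξ and ε > 0 such that every D_K contains a self-adjoint contraction a with ‖W(a)ξ − ξ‖ > ε. By (P1) we may replace a by faf, with f ∈ C_c(Ω∖K) and 0 ≤ f ≤ 1. Enlarging K by supp f and repeating gives an orthogonal sequence, contrary to Lemma 2.1.

Since e_K − e_{K′} ∈ D_{K∩K′} and the e_K commute, the net W(te_K) converges strongly for every t. Let A₁ be the C\*-algebra of nets generated by the constants and by ê = (e_K).

Apply Lemma 2.2(b) to the directed set of pairs (K,K′) and the small net D_{K∩K′}. Take 𝒮 to consist of the self-adjoint constants and the two nets e_K and e_{K′}. These two nets agree modulo I. Hence x_K − x_{K′} belongs to I for every x ∈ A₁. It follows that

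W₁(x) = lim_K W(x_K)

exists strongly for self-adjoint x ∈ A₁. It is unitary, with inverse W₁(−x). The map W₁ satisfies (P2), and the inclusion A → A₁ is tight.

We have e_K − e_K² ∈ D_K. So, by Lemma 2.2(b), the ideal generated by ê − ê² acts trivially. The ideal of nets tending to zero in norm also acts trivially. Therefore the image e of ê in the faithful quotient of A₁ is a projection with eh = h for h ∈ C₀(Ω).

Finally, let x ∈ A₁ be a self-adjoint contraction. The components of (ê − e_K)x(ê − e_K) at K′ ⊃ K are contractions in D_K. This gives (3).

**Step 3: iteration.** Let κ = max(dim H, ℵ₀). Start with the faithful quotient of A. By Steps 1 and 2 and transfinite recursion, construct a tight chain of faithful pairs A_β, for β < κ⁺, such that every commutative C\*-subalgebra of A_β has a support in A_{β+1}. The union M is complete, since κ⁺ has uncountable cofinality.

Let (hᵢ) be an orthogonal family of nonzero positive elements of M. The hereditary subalgebra generated by hᵢ contains a self-adjoint contraction aᵢ with W(aᵢ) ≠ 1. By Lemma 2.1, each vector is moved by only countably many W(aᵢ). So the family has at most κ members, and lies in some A_β. The algebra it generates therefore has a support e. We claim that, for y ∈ M,

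yhᵢ = 0 for all i ⟺ ye = 0.  (4)

The implication ⇐ holds because ehᵢ = hᵢ. For ⇒, note that x = ye equals y(e − e_K) for every K. By (3), the closure of x\*Mx acts trivially. Faithfulness gives x = 0.

Let R be the right annihilator of a subset of M. Choose a maximal orthogonal family (hᵢ) of nonzero positive elements in R, with support e. Then e ∈ R by (4). If x ∈ R, then (1−e)xx\*(1−e) lies in R and is orthogonal to all hᵢ, so it is zero. Thus R = eM, and M is an AW\*-algebra.

If gₙ ↓ 0, then by (4) the support of the projections gₙ − gₙ₊₁ is their supremum g₁. Now (3) says that (gₙMgₙ) is small. ∎

## 4. Automatic norm continuity

Let M be an AW\*-algebra, ρ a representation of G(M), and 𝒵 the centre of ρ(G(M))″. Call ρ *integral* if W(2πf) = 1 for every projection f.

**Proposition 4.1.** *Suppose ρ is nonzero and order continuous. Then there are a nonzero projection z ∈ 𝒵 and a representation χ: G(M) → U(𝒵z) such that χ⁻¹ρ is norm continuous and integral on zH.*

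For a C\*-subalgebra B ⊂ M, let Hₙ(B) be the set of vectors whose spectral measure for X(a) is supported in [−n,n], for every self-adjoint contraction a ∈ B. This is a closed subspace. It is invariant under G(B) and under every operator commuting with G(B). The group G(B) acts on it norm continuously. The spectral condition passes from a_k to a whenever W(ta_k) → W(ta) strongly for all t.

For a projection g, let K_g be the image of G(gMg) in G(M).

### 4.1. Three lemmas

**Lemma 4.2.** *Suppose ξ is a unit vector with ‖W(a)ξ − ξ‖ ≤ 1/2 for all self-adjoint a ∈ gMg with ‖a‖ ≤ π. Then there are a nonzero abelian projection Q of the commutant 𝒵′, with central support z ∈ 𝒵, and a representation χ₀: G(gMg) → U(𝒵z), such that ρ(k)Q = χ₀(k)Q.*

*Proof.* The algebra 𝒵′ is of type I, with centre 𝒵. The projection P onto the closure of 𝒵ξ is abelian in 𝒵′. Cut down by its central support. There is then a faithful normal semifinite trace on 𝒵′ with Tr(xP) = ⟨xξ,ξ⟩ for x ∈ 𝒵.

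Each element of K_g is a central element of G(M) times some exp ia, with a ∈ gMg and ‖a‖ ≤ π. So the K_g-conjugates of P have the form P′ = W(a)PW(a)\*. They satisfy

Tr(PP′) ≥ |⟨W(a)ξ,ξ⟩|² ≥ 49/64.

Let Y be the element of least L²(Tr)-norm in their closed convex hull. It is K_g-invariant. Moreover 0 ≤ Y ≤ 1, Tr(PY) > 1/2, and Tr(z′Y) ≤ Tr(z′P) for every projection z′ ∈ 𝒵.

Since Tr P = 1, the projection Q = 1_{(1/2,1]}(Y) is nonzero. If it were not abelian, it would dominate two orthogonal abelian projections with a common central support z′ ≠ 0. Each would have trace Tr(z′P), forcing Tr(z′Y) > Tr(z′P). So Q is abelian. It commutes with ρ(K_g), and the normal isomorphism Q𝒵′Q = 𝒵Q ≅ 𝒵z gives χ₀. ∎

**Lemma 4.3.** *For each δ ∈ (0,1) there is an integer n(δ) with the following property. If e and g are orthogonal projections with e ≾ g, and v is fixed by K_g, then*

dist(v, H_{n(δ)}(eMe)) ≤ 6 m_v(δ).

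*Proof.* Choose w with w\*w = e and ww\* ≤ g. Identify the corner of e + ww\* with eMe ⊗ M₂, so that e = e₁₁ and w = e₂₁. Put y = w + w\* and r = exp(iδy).

Let p₀ = e₂₂. For j = 1,2,3 let pⱼ = Ad(kⱼr)e₂₂, where kⱼ = exp(2πij e₂₂/3) ∈ K_g. On the sphere of rank-one projections, these are a pole and three distinct points of a circle of latitude. They therefore form a basis of the hermitian 2×2 matrices. The inverse function theorem gives δ′ > 0, depending only on δ, and continuous real functions sⱼ with sⱼ(0) = 0 and

exp(it e₁₁) = ∏_{j=0}^{3} exp(i sⱼ(t)pⱼ) for |t| ≤ δ′.

By functional calculus and path lifting, we obtain in G(M)

exp(ia) = ∏ⱼ exp(i sⱼ(a) ⊗ pⱼ) for a ∈ (eMe)_sa, ‖a‖ ≤ δ′.

The first factor lies in K_g. Each of the other three lies in K_g r K_g r⁻¹ K_g. Let E be the projection onto the K_g-fixed vectors. For η ∈ EH and such a, we get

‖W(a)η − η‖ ≤ 6‖W(δy)η − η‖.  (5)

Consider the operator Δ = E(W(δy) − 1)\*(W(δy) − 1)E on EH. It commutes with K_e. Indeed, a + waw\* commutes with y, and W(a + waw\*) commutes with E and agrees with W(a) on EH.

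So the spectral subspace V of Δ for [0,1/36] is K_e-invariant. By (5), ‖(W(a) − 1)|_V‖ ≤ 1 whenever ‖a‖ ≤ δ′. Hence V ⊂ Hₙ(eMe) for n ≥ 2/δ′. Finally, dist(v,V)² ≤ 36⟨Δv,v⟩ ≤ 36 m_v(δ)². ∎

**Lemma 4.4.** *Let (g_k) be a decreasing sequence of projections with (g_kMg_k) small. Suppose that, for some n, a unit vector v is within distance 1/2 of Hₙ((1−g_k)M(1−g_k)) for every k. Then Hₙ(M) ≠ 0.*

*Proof.* These subspaces decrease, so v is within distance 1/2 of their intersection. By Lemma 2.2(b), W(t(1−g_k)a(1−g_k)) → W(ta) strongly. The intersection therefore lies in Hₙ(M). ∎

We now prove Proposition 4.1, treating the properly infinite, finite type I and II₁ summands of M in succession. For a summand M₁, the projection onto Hₙ(M₁) lies in 𝒵. This remains true after twisting by a 𝒵-valued representation. Cutting by a projection of 𝒵, or twisting on one summand, preserves the hypotheses and conclusions for the other summands. So we may treat each summand separately, and we call it M.

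### 4.2. The properly infinite case

Choose g_k ↓ 0 with every g_k ∼ 1. By order continuity, Lemma 4.2 applies to g = g_k for large k.

Commutators span a dense subspace of gMg. Indeed, let s₁,…,s_m be isometries of gMg with orthogonal ranges. Then x − sᵢxsᵢ\* = [sᵢ\*, sᵢx], while ‖m⁻¹∑ sᵢxsᵢ\*‖ ≤ ‖x‖/m.

So χ₀ is trivial, and K_g fixes a unit vector v. Choose δ with 6m_v(δ) ≤ 1/2. Apply Lemma 4.3 to the pairs 1 − g_k, g_k for large k, and then apply Lemma 4.4. We get Hₙ(M) ≠ 0.

It remains to prove integrality. The map c(f) = W(2πf) ∈ 𝒵 is invariant under unitary equivalence and takes orthogonal sums to products. If 1 − f ∼ 1, write 1 − f = r + r′ with r ∼ r′ ∼ 1. Then f + r and r are unitarily equivalent, so c(f) = 1.

For general f, comparison splits M centrally into a part where 1 − f ∼ 1 and a part where f ∼ 1. On the second part, halving writes f as a sum of two projections whose complements are equivalent to 1. Hence c(f) = 1 always.

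### 4.3. The finite type I case

The central projections supporting the summands of type Iⱼ with j > J decrease to 0 as J → ∞. By Lemma 4.2, for large J the commutator subgroup of this tail has nonzero fixed vectors. On the space of these vectors the tail acts by elements of 𝒵, and we twist it away.

We may thus assume M = ⊕_{j≤J} Mⱼ(Cⱼ), with Cⱼ commutative. Twisting by a ↦ W(T(a)), where T is the centre-valued trace, we may also assume that the centre of M acts trivially.

Fix a unit vector ξ and δ > 0 with m_ξ(δ) ≤ 1/4. On each SU(j) choose a probability measure νⱼ which is symmetric, conjugation invariant, absolutely continuous and supported in {e^{ia} : tr a = 0, ‖a‖ ≤ δ}. It acts by a real scalar in each irreducible representation. These scalars tend to 0 at infinity, and have modulus less than 1 for nontrivial representations.

Let F = ⊕ Mⱼ(Cⱼ⁰), where the Cⱼ⁰ ⊂ Cⱼ are finite-dimensional unital subalgebras. The product of the special unitary groups of the blocks of F is simply connected, so it lifts to G(M). Let ν_F be the product of the measures νⱼ over these blocks.

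Suppose ν_F acts by a scalar ≥ 1/2 in an irreducible representation of this product. Then only boundedly many blocks act nontrivially, and each acts through a fixed finite set of representations. These bounds do not depend on F. So there is n, independent of F, such that the spectral subspace of ρ(ν_F) for [1/2,1] lies in Hₙ(F). Thus

dist(ξ,Hₙ(F))² ≤ 2⟨(1 − ρ(ν_F))ξ,ξ⟩ ≤ 1/2.

The algebras F are directed and have dense union. Hence Hₙ(M) ≠ 0, and we restrict to this subspace.

For integrality, put C = ⊕ Cⱼe₁₁ and tr(a) = (∑ aᵢᵢ)e₁₁ ∈ C. By Gleason's theorem [Gl], a commutative von Neumann algebra is injective in the category of commutative unital C\*-algebras. So there is a \*-homomorphism R: C\*(𝒵, X(C)) → 𝒵 which is the identity on 𝒵. Put τ = R∘X∘tr, a bounded 𝒵-valued trace.

Every projection f is unitarily equivalent to a diagonal one. Therefore W(2πf) = e^{2πiX(tr f)}. This operator lies in 𝒵, so it equals e^{2πiτ(f)}. Twisting by e^{iτ} makes the representation integral.

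### 4.4. The type II₁ case

**Step 1: descent to U(M).** Successive halving gives a sequence of projections with infimum 0, by finiteness. So Lemma 4.2 applies to some g obtained in this way. Then M = M_d(gMg), with g = e₁₁.

By (P4), χ(exp ia) = χ₀(exp i∑aᵢᵢ) defines a representation of G(M). Cut by z and twist by χ. Now K_g fixes QH. If g_k ≤ g and g_k ↓ 0, then (g_kMg_k) is small for χ₀, and hence remains small for the twisted representation.

Write gMg = M₂(B). The finite AW\*-algebra B has topological stable rank one. Rieffel [Ri2] proved that tsr C(𝕋,B) ≤ tsr B + 1, and that the connected stable rank is at most tsr + 1. So for k ≥ 3 the identity component of GL_k(C(𝕋,B)) is transitive on unimodular columns. It follows that every loop in GL_k(B) is homotopic to a loop in GL₂(B).

The kernel of G(M) → U(M) therefore lies in K_g. It acts by elements of 𝒵z that fix QH, and so acts trivially. We now have a representation ρ of U(M), and a unit vector v fixed by K_g.

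**Step 2: a controlling functional.** Put ε = 1/100. We claim that there is a positive functional φ on M such that

1 − Re⟨ρ(u)v,v⟩ ≤ ε + Re φ(1 − u) for all u ∈ U(M).  (6)

Otherwise every φ has a counterexample u = e^{ia_φ}, with ‖a_φ‖ ≤ π. Then φ(1 − cos a_φ) ≤ 2, so φ(a_φ²) ≤ π². Direct the positive functionals by their usual order. Then ψ(a_φ²) → 0 for every positive functional ψ.

Partition 1 into finitely many equivalent projections dᵢ, four of which sum to g. Then a_φ is the sum of the blocks dᵢa_φdᵢ and dᵢa_φdⱼ + dⱼa_φdᵢ for i < j. Fix one such net of blocks b_φ. It satisfies ψ(b_φ²) → 0 for every ψ, and it lies in a corner eMe with e = dᵢ + dⱼ for some i ≠ j.

Two of the four pieces of g are orthogonal to e. By Lemma 4.3, v is a limit of vectors η ∈ ⋃ₙ Hₙ(eMe). For such η, the map b ↦ X(b)η is bounded and linear.

The noncommutative little Grothendieck inequality [Ps, Ha] says that a bounded linear map T from a C\*-algebra to a Hilbert space satisfies ‖Tb‖² ≤ ψ(b²) for all self-adjoint b, for some positive functional ψ. So X(b_φ)η → 0. Consequently W(tb_φ)v → v for all t.

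By Lemma 2.2(a) we may add the blocks. This gives W(a_φ)v → v, contrary to the choice of a_φ. So (6) holds.

Now halve g repeatedly, each time keeping a half on which φ is smaller. This gives a sequence decreasing to 0 on which φ tends to 0. Let h be any member with φ(h) ≤ ε. By Lemma 4.4, it suffices to prove

dist(v, H_{2n}((1−h)M(1−h))) ≤ 1/2, with n independent of h.  (7)

**Step 3: an invariant energy.** Let E be the projection onto the K_h-fixed vectors. For a projection f ≤ 1 − h with f ≾ h, choose w with w\*w = f and ww\* ≤ h. Define a closed quadratic form on EH by

ℰ_f(η) = ‖X(w + w\*)η‖² ∈ [0,∞].

It has the following four properties.

(i) *It does not depend on w.* By finiteness, any two choices differ by a unitary of hMh.

(ii) *If f₁ ⊥ f₂ and f₁ + f₂ ≾ h, then ℰ_{f₁+f₂} = ℰ_{f₁} + ℰ_{f₂}.* Write w = w₁ + w₂ and yᵢ = wᵢ + wᵢ\*. Then y₁y₂ = 0, and both y₁ + y₂ and y₁ − y₂ compute ℰ_{f₁+f₂}. Apply the parallelogram law in the joint spectral measure of X(y₁) and X(y₂).

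(iii) *For u ∈ K_{1−h}, we have ℰ_{ufu\*}(ρ(u)η) = ℰ_f(η).* This follows from (i).

(iv) *We have ‖ |X(f)|^{1/2}η ‖² ≤ ℰ_f(η).* The elements y = w + w\*, y′ = i(w − w\*) and s = f − ww\* are Pauli matrices. In every representation of SU(2),

X(y)² + X(y′)² ≥ 2|X(s)|

as forms, because j(j+1) − k² ≥ |k| for |k| ≤ j. Now y′ is K_h-conjugate to y, and X(s) = X(f) on EH. This proves (iv).

Write 1 − h = e₁ + ⋯ + e_m, with each eᵢ equivalent to half of h. Put

ℰ = ∑ᵢ ℰ_{eᵢ}.

By (ii) and (iii), ℰ is invariant under every K_{eᵢ+eⱼ}. These subgroups topologically generate K_{1−h}, by (P3). The form ℰ defines a positive self-adjoint operator on the closure of its domain. Its spectral subspace Vₙ for [0,n] is therefore invariant under K_{1−h}.

By comparison and finiteness, every projection f ≤ 1 − h is unitarily equivalent in (1−h)M(1−h) to some ∑ fᵢ with fᵢ ≤ eᵢ. By (ii) and (iv), ∑|X(fᵢ)| ≤ ℰ as forms. Hence ‖X(f)|_{Vₙ}‖ ≤ n.

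A self-adjoint contraction with finite spectrum is a convex combination of commuting differences of projections. Using (P1), we conclude that

Vₙ ⊂ H_{2n}((1−h)M(1−h)).  (8)

**Step 4: a nearby vector of bounded energy.** Consider the pairs (B,b) ∈ B(H) × M that are limits of convex combinations of pairs (ρ(u),u). Here limits are strong in the first variable and in norm in the second. These pairs form a convex semigroup. Since (6) is affine, they satisfy

1 − Re⟨Bv,v⟩ ≤ ε + Re φ(1 − b).  (9)

The pair (E, 1−h) is one of them. Indeed, E is a strong limit of averages over K_h. Multiplying these averages by the average of 1 and 1 − 2h makes the second coordinate exactly 1 − h.

Let yᵢ = wᵢ + wᵢ\* compute ℰ_{eᵢ}. For small s > 0, the pair (cos²(sX(yᵢ)), cos²(syᵢ)) belongs to the semigroup. Hence so does the pair

B_s = m⁻¹ ∑ᵢ E cos²(sX(yᵢ)) E,  b_s = (1 − m⁻¹ sin²s)(1 − h).

Fix t > 0 with t‖φ‖ ≤ ε, and put k = ⌊tm/s²⌋. Then 1 − b_s^k ≤ h + t. So (9) gives

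1 − ⟨B_s^k v,v⟩ ≤ 3ε.

Let v_s ∈ EH be the component of v in the spectral subspace of B_s for [1 − 1/k, 1]. On the complementary subspace, B_s^k ≤ exp(−1). Therefore

‖v − v_s‖² ≤ 3ε/(1 − exp(−1)) < 1/16.

Also,

∑ᵢ ‖s⁻¹ sin(sX(yᵢ)) v_s‖² = ms⁻² ⟨(1 − B_s)v_s,v_s⟩ ≤ m/(ks²),

and the right side tends to 1/t as s → 0.

Let v′ be a weak limit point of v_s as s → 0. Testing against vectors in the domains of the X(yᵢ) gives ℰ(v′) ≤ 1/t. We also have ‖v − v′‖ ≤ 1/4. For n ≥ 16/t we get dist(v′,Vₙ) ≤ 1/4. Since t does not depend on h, (8) proves (7).

This completes the proof of Proposition 4.1. ∎

## 5. Highest weights and Rieffel induction

Write ⊙ for the algebraic tensor product and Sym for averaging over permutations. A linear map Φ from a \*-algebra to B(V) is *completely positive* if all the matrices [Φ(xᵢ\*xⱼ)] are positive. The product of two such maps with commuting ranges is completely positive on the tensor product, by the Schur product theorem.

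The next lemma is essentially a case of [BN2, Theorem 3.2]. We give a direct proof.

**Lemma 5.1.** *Let B be an AW\*-algebra and θ a \*-representation of the algebra of symmetric tensors in B^{⊙p}. Suppose Φ = θ∘Sym is bounded as a multilinear map. Then Φ is completely positive.*

*Proof.* First suppose B is a sum of algebras of type Iⱼ with j < p. Then finite sets can be approximated from finite-dimensional subalgebras. For those the assertion is clear, since Sym is a conditional expectation of C\*-algebras.

Next suppose B has no such summand. There are orthogonal equivalent projections d₁,…,d_p and a finite partition 1 = ∑ r_k with r_k ≾ d₁. Choose partial isometries t_{l,k} from r_k into d_l. The tensors t = t_{1,k₁} ⊗ ⋯ ⊗ t_{p,k_p} satisfy ∑ t\*t = 1. For a fixed t, put yᵢ = txᵢ. Then γ(yᵢ)\*yⱼ = 0 for every permutation γ ≠ 1. Hence

Sym(yᵢ\*yⱼ) = p! Sym(yᵢ)\* Sym(yⱼ).

Applying θ and summing over t proves positivity.

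In general B = B₁ ⊕ B₂, with summands of these two kinds. Then B^{⊙p} is a direct sum of ideals, each of which is a permutation of some B₁^{⊙a} ⊙ B₂^{⊙b}. Put c = p!/(a!b!). On the separately symmetric tensors in this ideal, c·Sym is a \*-homomorphism. Thus

Φ(x ⊗ y) = c⁻¹ θ₁(Sym x) θ₂(Sym y)

for commuting \*-representations θ₁ and θ₂. The first two cases now apply. ∎

**Proposition 5.2.** *Let M be an AW\*-algebra and ρ a nonzero, norm-continuous, integral representation of G(M). Let n be the largest eigenvalue of X(2e − 1) as e ranges over all projections. Then ρ contains a nonzero tensor representation of some type (p,q) with p + q = n. Consequently, ρ is a direct sum of tensor representations.*

*If M is a von Neumann algebra and X is normal, the σᵢ and σ′ⱼ can be chosen normal.*

*Proof.* The map X extends to a bounded, complex-linear, \*-preserving Lie homomorphism M → B(H). The operators X(2e − 1) have uniformly bounded integer spectra, so the maximum n is attained. Fix e attaining it, and put f = 1 − e. There is a nonzero joint eigenspace V on which X(e) = p and X(f) = −q, with p + q = n.

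Maximality has two consequences.

- The subalgebra 𝔫 = eMf annihilates V, because it raises the eigenvalue of X(e − f) by 2.
- The subalgebra 𝔩 = eMe ⊕ fMf preserves V. On V we have X(e′) ≥ 0 for projections e′ ≤ e, and X(f′) ≤ 0 for projections f′ ≤ f. This follows by replacing e with e − e′ or e + f′.

In particular p, q ≥ 0.

*The action on V is polynomial.* In the unital algebra B = eMe, define

P(1 + a) = exp X(log(1 + a))|_V for ‖a‖ < 1.

If a = ∑ aⱼeⱼ is self-adjoint with finite spectrum, then for small ζ ∈ ℂ

P(1 + ζa) = ∏ⱼ (1 + ζaⱼ)^{X(eⱼ)}.

The exponents commute, have nonnegative integer spectra, and sum to p. So this is a polynomial in ζ of degree at most p. The Taylor terms of P of higher degree thus vanish on a dense subset of B_sa, and hence vanish identically.

So P extends to a polynomial on B. It is multiplicative and \*-preserving near 1, and therefore everywhere. It is homogeneous of degree p, since X(e) = p on V.

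The elements b^{⊗p} span the symmetric tensors. So the polarization Φ of P satisfies the hypotheses of Lemma 5.1, and is completely positive. The same argument, applied to −X on (fMf)^op, gives a completely positive map Ψ on the q-th tensor power. The ranges of Φ and Ψ commute.

*Induction.* Fix a unit vector v ∈ V. On M^{⊙p} ⊙ (M^op)^{⊙q} define

ω(x ⊗ y) = ⟨Φ(e^{⊗p} x e^{⊗p}) Ψ(f^{⊗q} y f^{⊗q}) v, v⟩.

This is a state. Indeed, every matrix [eaᵢ\*aⱼe] is a finite sum of matrices [bᵢ\*bⱼ] with bᵢ ∈ eMe, and likewise for f in M^op. Apply this in each tensor factor and use complete positivity.

The GNS construction for ω gives commuting representations σᵢ, σ′ⱼ and a cyclic vector v′. They are bounded, because unitaries span M. Let ρ′ be the representation (1). Its differential is X′ = ∑σᵢ − ∑σ′ⱼ.

We have σᵢ(e)v′ = v′ = σ′ⱼ(f)v′. Hence X′(𝔫)v′ = 0. By construction,

⟨e^{iX′(a)}v′,v′⟩ = ⟨e^{iX(a)}v,v⟩ for self-adjoint a ∈ 𝔩.

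So v and v′ define the same functional on the enveloping algebra 𝒰(𝔩). By the Poincaré–Birkhoff–Witt theorem,

𝒰(M) = 𝒰(𝔩) ⊕ (𝔫\*𝒰(M) + 𝒰(M)𝔫).

Both functionals vanish on the second summand. So v and v′ generate equivalent representations. The direct sum decomposition follows by Zorn's lemma.

*Normality.* Suppose X is normal. Then ⟨σᵢ(a)v′,v′⟩ = p⁻¹⟨X(eae)v,v⟩ is a normal functional of a. The projection onto the normal part of σᵢ commutes with all the σ's and σ′'s, and it fixes the cyclic vector v′. So it equals 1. The same argument applies to the σ′ⱼ. ∎

## 6. Proofs of Theorems A and B

**Proof of Theorem A.** For nonunital A we have G(A⁺) = ℝ × G(A), so we may assume A is unital. Extend ρ to G(M) by Proposition 3.1. This does not change 𝒵.

By Proposition 4.1 and Zorn's lemma, 1 is an orthogonal sum of projections in 𝒵, on each of which ρ becomes norm continuous and integral after a 𝒵-valued twist. Let χ be the direct sum of these twists. Apply Proposition 5.2 to each summand of χ⁻¹ρ, and pull back to A. This gives ρ = χλ.

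(1) If ρ is a factor representation, then χ is scalar, so χ = χ_τ by (P4). The factor representation λ embeds in a multiple of any of its nonzero summands. A multiple of a tensor representation is a tensor representation.

(2) If A has no tracial state, commutators span a dense subspace of A. So χ is trivial by (P4).

(3) If A is of type I, so are T_{p,q}(A⁺) and all its C\*-subalgebras. Now use (1). Conversely, a nondegenerate representation of A generates the same von Neumann algebra as its restriction to U₀(A). ∎

**Proof of Theorem B.** Write ρ = χλ as in Theorem A. Both ρ and λ descend to U(N), so χ does too. We first show that χ is a direct sum of norm-continuous representations. Let X_χ denote its generators.

On the properly infinite summand, χ is trivial by (P4). On the II₁ summand, split a projection f into 2^k equivalent pieces, one of which is f₁. By (P4), χ(exp(2πif/2^k)) = χ(exp 2πif₁) = 1. So χ is trivial there as well.

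On the finite type I summand, every projection is unitarily equivalent to one in a fixed diagonal abelian subalgebra. For finite partitions 𝒫 of 1 in that subalgebra, put

N_𝒫 = ∑_{f∈𝒫} |X_χ(f)|.

These operators commute and increase under refinement. The X_χ(f) have integer spectrum. So for each δ > 0 there is an n, independent of 𝒫, such that ∏ sinc(δX_χ(f)) ≤ 1/2 wherever N_𝒫 > n. By (2), applied to χ and a unit vector ξ, this set has spectral measure at most 2m_ξ(δ).

Thus the projections ⋀_𝒫 1_{[0,n]}(N_𝒫) increase to 1. They lie in the centre of ρ(U(N))″, and χ is norm continuous on each of their ranges.

So ρ is a direct sum of norm-continuous integral representations, and Proposition 5.2 applies to each of them.

On each such summand, X(a) is the limit of (W(ta) − 1)/(it), uniformly for ‖a‖ ≤ 1. So X is normal if ρ is σ-strongly continuous, and the last part of Proposition 5.2 applies. Conversely, (1) is σ-strongly continuous when all its factors are normal. ∎

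## 7. The unitary dual and the characters

Assume that A has no nonzero finite-dimensional representation, and put N = A\*\*. Then N has no finite type I summand. So it contains a unital copy of M_k for every power k of 2.

A nondegenerate representation θ of S_{p,q}(A) is contained in the restriction of a nondegenerate representation of T_{p,q}(A). The factors of the latter extend to commuting normal representations of N and N^op. The elements x^{⊗p} ⊗ y^{⊗q} span a dense subspace of S_{p,q}. Hence, by Kaplansky's density theorem, θ extends canonically to S_{p,q}(N) and generates the same von Neumann algebra 𝓡.

Likewise, θ(Γ(U(N))) and θ(Γ(U₀(A))) generate the same von Neumann algebra 𝓜 ⊂ 𝓡. Let H° be the space of θ°. Fix a projection e₀ ∈ N with e₀ ∼ 1 − e₀, and put P = P_{e₀,1−e₀}.

**Lemma 7.1.** *We have P ∈ 𝓜 and P𝓜P = P𝓡P. The algebraic ideal of 𝓡 generated by P is all of 𝓡, and 𝓜PH spans a dense subspace of H°. Consequently, restriction to H° is an isomorphism from the commutant of θ onto the commutant of θ°.*

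*Proof.* For any projection e, the operator P_{e,1−e} is the spectral projection of X(2e − 1) for the value p + q. So P ∈ 𝓜.

Let u = u₁ + u₂ be a unitary that is block diagonal for e₀ and 1 − e₀. Then θ(Γ(u))P = θ(u₁^{⊗p} ⊗ (u₂\*)^{⊗q}). These operators span a weakly dense subspace of P𝓡P. So P𝓜P = P𝓡P.

Choose a unital M_{2k} ⊂ N in which e₀ has rank k ≥ p, q. By Schur–Weyl duality, e₀^{⊗p} ⊗ (1−e₀)^{⊗q} is nonzero in every simple summand of S_{p,q}(M_{2k}). This gives the assertion about the ideal.

Now let e ⊥ f. On the finite summand of N, divide each of e and f into at least 2(p+q) equivalent pieces. Then P_{e,f} is a join of projections P_{e′,f′}, where e′ contains at most p of these pieces and f′ at most q. On the properly infinite summand we leave e and f unchanged.

By comparison, there is an isometry s ∈ N with se′s\* ≤ e₀ and sf′s\* ≤ 1 − e₀. Every isometry in N is a σ-strong limit of unitaries, by the Wold decomposition. So θ(Γ(s)) ∈ 𝓜. This isometry carries the range of P_{e′,f′} into PH. Applying its adjoint shows that this range lies in 𝓜PH.

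Both commutants are therefore isomorphic, by restriction to PH, to the commutant of P𝓡P. ∎

**Proof of Theorem C.** By Lemma 7.1, θ° is irreducible exactly when θ is. Applying the lemma to θ₁ ⊕ θ₂ shows that, for fixed (p,q), θ₁° ≅ θ₂° exactly when θ₁ ≅ θ₂.

*Surjectivity.* By Theorem A, it suffices to show that every nonzero tensor representation λ contains a nonzero θ°.

Splitting off the degenerate parts of the σᵢ and σ′ⱼ, we see that some nonzero subrepresentation H₁ of λ embeds in a θ∘Γ with θ nondegenerate. This splitting does not increase p + q. Choose H₁ and θ with p + q minimal.

Suppose every P_{e,1−e} vanished on H₁. Then Proposition 5.2, applied to U(N) acting on H₁, would give a tensor subrepresentation of smaller degree. This contradicts minimality. The projections P_{e,1−e} preserve H₁, so H₁ ∩ H° ≠ 0. By Lemma 7.1, this intersection carries θ₁° for a subrepresentation θ₁ of θ.

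*Injectivity.* The differential of χ_τθ° extends normally to N, and e^{2πiX(f)} = e^{2πiτ(f)} for every projection f. So two possible traces τ differ by a normal trace that takes integer values on projections. Such a trace vanishes on the properly infinite summand. It vanishes on the II₁ summand by halving. Thus τ is determined.

For θ°, the spectra of all the X(f) lie in [−q,p], and both endpoints occur on PH. So p and q are determined, and then so is θ. ∎

**Proof of Theorem D.** Indecomposable characters correspond to quasi-equivalence classes of finite factor representations.

*The listed functions are indecomposable.* Let τ = τ₁ ⊗ ⋯ ⊗ τ_p ⊗ τ′₁ ⊗ ⋯ ⊗ τ′_q be a product of extremal tracial states. Distinct extremal traces have disjoint GNS representations, each generating a II₁ factor. So in the GNS representation of τ, the algebra S_{p,q} generates a tensor product of fixed algebras (R^{⊗k})^{𝔖_k}, with each R a II₁ factor.

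Nontrivial permutations act by outer automorphisms of R^{⊗k}, so these fixed algebras are factors; see [Nes] and [BN2, §6]. Hence τ restricts to an extremal trace on S_{p,q}. Let θ be a corresponding factor representation.

Use the diagonal projections of a unital M_k ⊂ N. The join of the associated P_{e,f} has trace at least 1 − pq/k. Letting k → ∞ gives H° = H. By Lemma 7.1, θ° is a factor representation, and its character is τ∘Γ. Multiplying by ψ preserves indecomposability.

*There are no others.* By Theorem A and the surjectivity argument above, a finite factor representation is quasi-equivalent to some ψθ°, with ψ scalar. By Lemma 7.1, 𝓡 is a factor and P𝓡P is finite. Since P generates 𝓡 as an algebraic ideal, 𝓡 is finite. Let t be the resulting extremal tracial state of S_{p,q}(N).

The algebra S_{p,q}(N) is the corner of T_{p,q}(N) ⋊ Σ cut out by the averaging projection of Σ. This corner is full. That is already true for M_k ⊂ N with k ≥ p, q, because every irreducible representation of Σ occurs in (ℂ^k)^{⊗(p+q)}.

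So t extends to a bounded positive factorial trace t̃ on the crossed product. In its GNS representation, the finite group Σ acts ergodically on the centre of T_{p,q}(N)″. Thus the restriction of t̃ to T_{p,q}(N) is a multiple of the Σ-average of one extremal trace τ. An extremal trace on a tensor product is a product of extremal traces τᵢ, τ′ⱼ.

The averaging projection commutes with S_{p,q}(N). So t is dominated by a multiple of the restriction of τ. That restriction is extremal, by the first part of the proof applied to the C\*-algebra N. Hence it equals t.

The functionals ∑τᵢ and ∑τ′ⱼ are obtained by evaluating t on sums of one-variable tensors, so they are normal. Each τᵢ and τ′ⱼ is therefore normal on N, and restricts to an extremal trace of A. By the first part of the proof, the character is ψ·(τ∘Γ). ∎

## References

[Be] S. K. Berberian, *Baer \*-Rings*, Springer, 1972.

[BN1] D. Beltiţă and K.-H. Neeb, Schur–Weyl theory for C\*-algebras, arXiv:1101.6034.

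[BN2] D. Beltiţă and K.-H. Neeb, Polynomial representations of C\*-algebras and their applications, arXiv:1608.02445.

[EI] T. Enomoto and M. Izumi, Indecomposable characters of infinite dimensional groups associated with operator algebras, arXiv:1308.6329.

[Gl] A. M. Gleason, Projective topological spaces, Illinois J. Math. 2 (1958).

[Ha] U. Haagerup, The Grothendieck inequality for bilinear forms on C\*-algebras, Adv. Math. 56 (1985).

[JN] B. Janssens and K.-H. Neeb, Norm continuous unitary representations of Lie algebras of smooth sections, arXiv:1302.2535.

[Ki] A. A. Kirillov, Representations of the infinite-dimensional unitary group, Dokl. Akad. Nauk SSSR 212 (1973).

[La] N. P. Landsman, Representations of the infinite unitary group from constrained quantization, J. Nonlinear Math. Phys. 6 (1999).

[Ne] K.-H. Neeb, Unitary representations of unitary groups, arXiv:1308.1500.

[Nes] N. Nessonov, Schur–Weyl duality for the unitary groups of II₁-factors, arXiv:1312.0824.

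[NS] K.-H. Neeb and H. Seppänen, Borel–Weil theory for groups over commutative Banach algebras, J. reine angew. Math. 655 (2011).

[Ol] G. I. Olshanski, Unitary representations of the infinite-dimensional classical groups U(p,∞), SO₀(p,∞), Sp(p,∞) and the corresponding motion groups, Funct. Anal. Appl. 12 (1978).

[Pa] A. L. T. Paterson, Harmonic analysis on unitary groups, J. Funct. Anal. 53 (1983).

[Pi] D. Pickrell, The separable representations of U(H), Proc. Amer. Math. Soc. 102 (1988).

[Ps] G. Pisier, Grothendieck's theorem for noncommutative C\*-algebras, with an appendix on Grothendieck's constants, J. Funct. Anal. 29 (1978).

[Ri1] M. A. Rieffel, Induced representations of C\*-algebras, Adv. Math. 13 (1974).

[Ri2] M. A. Rieffel, Dimension and stable rank in the K-theory of C\*-algebras, Proc. London Math. Soc. 46 (1983).

[So] S. Solecki, Unitary representations of the groups of measurable and continuous functions with values in the circle, arXiv:1409.5848.
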